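\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb,amscd}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}\newcommand{\A}{\mathbb A}\newcommand{\TT}{\mathbb T}
\newcommand{\cO}{\mathcal O}\newcommand{\cS}{\mathcal S}\newcommand{\cH}{\mathcal H}
\newcommand{\fc}{\mathfrak c}\newcommand{\fs}{\mathfrak s}\newcommand{\fa}{\mathfrak a}
\newcommand{\fl}{\mathfrak l}\newcommand{\fq}{\mathfrak q}
\newcommand{\Yb}{\overline Y}\newcommand{\At}{\widetilde A}
\newcommand{\Tht}{\widetilde\Theta}\newcommand{\Nm}{\mathrm N}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Spec}{Spec}
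\DeclareMathOperator{\Sel}{Sel}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\ev}{ev}\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Disc}{Disc}

\begin{document}

\title{Lichtenbaum's class number formula away from the discriminant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every number field $F$ and every $n\ge2$, we prove Lichtenbaum's formula for $\zeta_F^*(1-n)$ at each odd prime $p$ that is unramified in $F$ or satisfies $[F(\mu_p):F]\mid n-1$. In particular, every number field satisfies Lichtenbaum's conjecture for all $n$ in an arithmetic progression. For totally complex $F$ we prove one of the two predicted divisibilities at every odd prime.
\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a number field with ring of integers $\cO$. Write $\zeta_F^*(a)$ for the leading coefficient of its zeta function at $s=a$. The class number formula of Dirichlet and Dedekind is equivalent to $\zeta_F^*(0)=-hR/w$. Jordan and Poonen \cite{JP} extended that formula from $\Spec\cO$ to reduced affine arithmetic schemes of pure dimension~$1$.

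One can instead keep the scheme and move the point. For $n\ge2$, let $R_n(F)$ be the covolume of $K_{2n-1}(\cO)$ under Beilinson's regulator, normalized as in \cite[Theorem~2.1]{BdJ}, and put
\[
\delta_n(F)=\frac{|\zeta_F^*(1-n)|}{R_n(F)}\cdot\frac{\#K_{2n-1}(\cO)_{\rm tors}}{\#K_{2n-2}(\cO)} .
\]
Borel \cite{Bor} proved that $\delta_n(F)$ is rational. \emph{Lichtenbaum's conjecture} \cite{Lic} asserts that it is a power of~$2$. This is the odd part of the Bloch--Kato conjecture for $\zeta_F$ \cite[Theorem~1.4.1]{HK}. The cases that we know of in the literature are the following.
\begin{itemize}
\item $F$ is totally real and $n$ is even, so that there is no regulator \cite{Wil} (see \cite{Che} for the power of $2$).
\item $F$ is abelian over $\Q$ \cite{KNF,HK,BG}.
\item $F$ is abelian over an imaginary quadratic field, at suitable split primes \cite{JL}.
\end{itemize}
These rest on modular forms, cyclotomic units or elliptic units. Our results need no hypothesis on the Galois group of $F$.

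\begin{theorem}[Higher class number formula]\label{T:main}
Let $F$ be a number field, let $n\ge2$, and let $p$ be an odd prime. Then $\delta_n(F)$ is a $p$-adic unit if either
\begin{enumerate}
\item[(i)] $p$ is unramified in $F$, or
\item[(ii)] $[F(\mu_p):F]$ divides $n-1$.
\end{enumerate}
\end{theorem}

\begin{corollary}
Lichtenbaum's conjecture holds for $F$ and $n$ whenever $n-1$ is divisible by $p-1$ for every prime $p\mid\Disc F$.
\end{corollary}

\begin{theorem}[Divisibility and periodicity]\label{T:div}
If $F$ is totally complex, then $\delta_n(F)\in\Z[1/2]$ for all $n\ge2$. Whether an odd prime $p$ divides $\delta_n(F)$ depends only on $n$ modulo $[F(\mu_p):F]$.
\end{theorem}

\begin{remark}
We do not prove the whole conjecture. What remains is the case in which $p$ ramifies in $F$ and (ii) fails. There the groups $H^2(F_v,\Z_p(i))$ for $v\mid p$ can make the congruence of Section~\ref{S:Smith} read $0\equiv0$.
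\end{remark}

\begin{remark}
The proof borrows from many sources. Refining Borel's volume argument integrally is the aim of \cite{HK2}, and relations between $K_2$ and Bianchi manifolds appear in \cite{CV,BdJ}. Lemma~\ref{L:RBS} is a variant of a theorem of Clausen and Jansen \cite{CJ}. Section~\ref{S:Kol} combines Kolyvagin's method, in the form of \cite{MR}, with operations like those of \cite{Ven}. Our Eisenstein class is a characteristic $q$ relative of those in \cite{Nor,BKL,KS}, and the role of partial Frobenius maps is suggested by \cite{NS}. The cocycles of Section~\ref{S:one} are due to Spie\ss\ \cite{Spi}. Section~\ref{S:Smith} is in the spirit of \cite{Bro,TV}.
\end{remark}

\subsection{Outline of the article}
Section~\ref{S:primes} chooses auxiliary primes. Section~\ref{S:fund} shows that the fundamental class of the locally symmetric space for $\GL_N$ is a product of $K$-theory elements with regulators $\zeta_F^*(0),\dots,\zeta_F^*(1-N)$. Section~\ref{S:Kol} deforms this class in a polynomial family and identifies the family with a product of Selmer determinants.

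To isolate one factor we use a supersingular abelian variety with an action of $\cO$, which exists for every totally complex field. Section~\ref{S:ss} constructs its Eisenstein class. Section~\ref{S:one} integrates that class over a unit torus to get an analogue of a Stickelberger element, and Section~\ref{S:Stokes} identifies this element with the weight $n$ factor by Stokes's theorem.

Section~\ref{S:Smith} uses an element of order $p$ in $\GL_{p-1}$ to treat the weights $2,\dots,p-1$. Section~\ref{S:end} completes the proofs, and Section~\ref{S:ex} gives examples.

\section{Auxiliary primes}\label{S:primes}

Until Section~\ref{S:real}, $F$ is totally complex of degree $2g\ge4$, and $r=[F(\mu_p):F]$. Fix a bound $N_0\ge p$ for all weights and ranks that will occur. Fix distinct primes $\fc,\fs\nmid p$, each of whose Frobenius elements generates the procyclic group $\Gal(F(\mu_{p^\infty})/F)$. Take $\fc$ of large residue characteristic, so that level $\fc$ is neat in $\GL_N$ for $N\le N_0$. Fix a finite set $\Sigma$ of primes, containing those dividing $p\fc\fs$, such that $\cO_\Sigma$ is principal. Fix nontorsion elements $\varepsilon_i\in K_{2i-1}(\cO)$ for $1\le i\le N_0$. For $i\ge2$ and $j=1,2$, the Chern character identifies $K_{2i-j}(\cO)\otimes\Z_p$ with $H^j(\cO[1/p],\Z_p(i))$ \cite[VI.8]{Wei}.

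Let $k\ge2$ and $\Lambda=\Z/p^k$. A \emph{Kolyvagin prime} is a prime $\fl\notin\Sigma$ with $\Nm\fl\equiv1\pmod{p^k}$. Choose a surjection $\log\colon F_\fl^\times\to\Lambda$ that kills a uniformizer. A choice of root of unity identifies $H^1(F_\fl,\Lambda(i))$ with $F_\fl^\times\otimes\Lambda$. We thus obtain functionals
\[
\val_\fl,\qquad\log_\fl,\qquad\lambda_\fl=\val_\fl+t_\fl\log_\fl
\]
on each $H^1(F,\Lambda(i))$, where $t_\fl$ is a variable.

For each $k$, choose a large rational prime $q$ whose Frobenius in the Galois closure of $F(\mu_{p^k})$ is a complex conjugation. Then $q\cO=\fq_1\cdots\fq_g$, where the $\fq_j$ are Kolyvagin primes of norm $q^2$. We write $Q$ for a set of $\nu$ Kolyvagin primes not dividing $q$, and $t=(t_\fl)_{\fl\in Q}$. \emph{Bounded} means bounded independently of $k,q,Q$. The symbol $\doteq$ denotes equality up to a unit of $\Lambda$ or $\Z_p$.

We use three kinds of local conditions $L_v\subseteq H^1(F_v,\F_p(i))$. Conditions not listed are unramified.
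\begin{itemize}
\item[$(A_i)$] Here $i\ge2$. For $v\mid p$, $L_v$ is the image of $H^1(F_v,\Z_p(i))$. Also $L_\fc=0$, $L_\fs$ is everything, and $L_{\fq_j}=0$ for all $j$.
\item[$(B)$] Here $i=1$. For $v\mid p$, $L_v$ is a hyperplane. The other conditions are as in $(A_i)$.
\item[$(C)$] Here $i=1$ and $p$ is unramified in $F$. For $v\mid p$, $L_v$ is the image of $\cO_v^\times$. Also $L_\fc=0$, and $L_{\fq_j}=0$ for $j<g$.
\end{itemize}
For $t\in\F_p^Q$, let $\Sel(Q,t)$ be the Selmer group obtained by changing the condition at each $\fl\in Q$ to $\lambda_\fl=0$.

\begin{lemma}\label{L:primes}
Given finitely many structures of these kinds, we can choose for each large $k$ a set $Q$ of bounded size such that
\begin{enumerate}
\item[(a)] for each structure, $\Sel(Q,t)=0$ for some $t\in\F_p^Q$, and
\item[(b)] the valuations of $\log_\fl(\varepsilon_i)$ for $\fl\in Q$ and $i\le N_0$ are bounded.
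\end{enumerate}
\end{lemma}

\begin{proof}
The Greenberg--Wiles formula shows that $\Sel(Q,t)$ and its dual Selmer group have the same dimension. Indeed, the places above $p$ contribute $2g$, the infinite places contribute $-g$, and $\fc$ cancels the term $H^0(F,\F_p(i))$. In cases $(A_i)$ and $(B)$, the $\fq_j$ contribute $-g$ and $\fs$ cancels $H^0(F,\F_p(1-i))$. In case $(C)$, the $\fq_j$ contribute $1-g$ and $H^0(F,\F_p)$ contributes $-1$.

Suppose that these groups contain nonzero classes $x$ and $y$, respectively. A nonzero class inflated from $\Gal(F(\mu_{p^\infty})/F)$ is nontrivial at $\fc$ and at $\fs$, and in case $(C)$ it is ramified at $p$. So $x$ and $y$ restrict to nonzero homomorphisms on the absolute Galois group of $F(\mu_{p^\infty})$. Choose $\sigma$ in that group with $x(\sigma)\ne0$ and $y(\sigma)\ne0$. The $\varepsilon_i$ restrict to nonzero homomorphisms to $\Z_p$, so we can fix $\tau$, independent of $k$, with all $\varepsilon_i(\tau)\ne0$. For some $0\le m\le N_0$, all the $\varepsilon_i(\sigma\tau^{pm})$ have bounded valuation.

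Add to $Q$ a prime $\fl$ with Frobenius close to $\sigma\tau^{pm}$, and set $t_\fl=1$. By reciprocity against $y$, relaxing the condition at $\fl$ adds no classes. So the new Selmer group is the kernel of $\log_\fl$ on the old one, and it does not contain $x$. The initial dimension is bounded, so we reach $0$ in boundedly many steps. Treat the structures one at a time, putting $t_\fl=0$ at the primes chosen for the others.
\end{proof}

\section{The fundamental class}\label{S:fund}

Let $G=\GL_N$. Let $X$ be the space of Hermitian metrics on $(F\otimes\R)^N$ modulo $\R_{>0}$; its dimension is $D_N=gN^2-1$. Let $\mathcal K\subset G(\widehat\cO)$ be the principal congruence subgroup of level $\fc$, and let $m_N$ be its index. Then
\[
Y_N=G(F)\backslash(X\times G(\A_f)/\mathcal K)
\]
is an oriented manifold. Let $\pi\colon Y_N^{\rm BS}\to\Yb_N$ be the map from its Borel--Serre compactification to its reductive Borel--Serre compactification, which collapses the nilmanifolds in the faces. The stratum of $\Yb_N$ of type $(n_1,\dots,n_s)$ has dimension $g\sum n_i^2-s$. The boundary therefore has codimension at least $2$, and $\Yb_N$ has a fundamental class.

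\begin{lemma}\label{L:RBS}
Let $\cO_\Sigma\subseteq\cO'\subseteq F$ be a ring. On chains with coefficients in $\Z_{(p)}$, the classifying map $Y_N\to BG(\cO')$ extends naturally to $\Yb_N$. On a stratum with Levi subgroup $L$, it is given by the classifying map to $BL(\cO')$. The same holds equivariantly for the tower of all levels at primes inverted in $\cO'$.
\end{lemma}

\begin{proof}
For standard parabolic subgroups $P\subseteq P'$, let $Y(P,P')$ be the closed face of type $P$ in the Borel--Serre compactification of the stratum of type $P'$. Under inclusion of faces and collapse of nilmanifolds, these spaces have homotopy colimit $\Yb_N$. Indeed, the fiber over a point of type $P''$ is the homotopy colimit of the nilmanifolds of $U_{P''}/U_{P'}$, whose final term $P'=P''$ is a point.

Each $Y(P,P')$ is a free quotient of a union of contractible spaces by $(P/U_{P'})(\cO')$. So $\Yb_N$ maps to the homotopy colimit $\mathbf B$ of the spaces $B(P/U_{P'})(\cO')$, compatibly with right translations. The map $P(\cO')\to(P/U_{P'})(\cO')$ is an isomorphism on $\Z_{(p)}$-homology. With $\F_p$-coefficients this is because $U_{P'}(\cO')$ is acyclic. With $\Q$-coefficients it is because a suitable central element of the Levi subgroup acts on the higher homology of $U_{P'}(\cO')$ by positive powers of $p$. Hence $\mathbf B$ has the homology of the homotopy colimit of the $BP(\cO')$, which is $BG(\cO')$.
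\end{proof}

The standard representation has \'etale Chern classes $c_i\in H^{2i}(G(\cO'),R\Gamma(\cO',\Lambda(i)))$. Since $\Lambda$ is self-injective, a functional $\phi$ on $H^1(\cO',\Lambda(i))$ is the same as a morphism $R\Gamma(\cO',\Lambda(i))\to\Lambda[-1]$. Applying it to $c_i$ gives a \emph{class of weight $i$},
\[
\omega_\phi\in H^{2i-1}(G(\cO'),\Lambda).
\]
Any $\phi$ extends to $\cO'=F$. By Lemma~\ref{L:RBS} we may view $\omega_\phi$ on $\Yb_N$. The same definition works with $\Q_p$ in place of $\Lambda$ when $\cO'=\cO_\Sigma$.

Put $g_1=g-1$, and $g_i=g$ for $i\ge2$, so that $\sum_{i\le N}g_i(2i-1)=D_N$. Let $\beta_i\in\bigwedge^{g_i}K_{2i-1}(\cO)_\Q$ be an element with regulator $\pm\zeta_F^*(1-i)$.

\begin{proposition}\label{P:volume}
For functionals $\phi_{ij}$ on $H^1(\cO_\Sigma,\Q_p(i))$, we have
\[
\int_{\Yb_N}\prod_{i=1}^N\prod_{j=1}^{g_i}\omega_{\phi_{ij}}
\doteq m_N\prod_{i=1}^N\langle\phi_{i1}\wedge\dots\wedge\phi_{ig_i},\beta_i\rangle,
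\]
with a unit independent of the $\phi_{ij}$.
\end{proposition}

\begin{proof}
A product of Chern classes has no rational component in $H^1(\cO_\Sigma,\Q_p(i))$. So $\omega_\phi$ is the primitive class given on $K_{2i-1}$ by $\pm(i-1)!\,\phi$. Likewise, the real Deligne Chern class at a place $\sigma$ is the primitive class given by $\pm(i-1)!$ times Beilinson's regulator at $\sigma$. Since $[\Yb_N]$ gives a rational homology class of $G(\cO_\Sigma)$, it suffices to prove that the product of the real classes has integral $\pm2^am_N\prod_i\zeta_F^*(1-i)$ for some $a\in\Z$.

For $i\ge2$, the real class is represented by a multiple $b_{i,\sigma}$ of the invariant form $\operatorname{tr}(h_\sigma^{-1}dh_\sigma)^{2i-1}$ on $X$. In Lie algebra cohomology it is $\pm2\pi\operatorname{Im}x_i$, where $x_i$ is the transgression of $c_i$ \cite{Bur}. For $i=1$ we use $d\log\det h_\sigma$ minus its average over $\sigma$. In horospherical coordinates, the terms involving unipotent directions are damped by the boundary coordinates. So these forms extend smoothly to $Y_N^{\rm BS}$, and on each face they are pulled back from the corresponding forms for the Levi subgroup. They therefore represent the same classes on $\mathbf B$, and the pairing with $[\Yb_N]$ is their integral over $Y_N$.

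Integrate first along the fibers of $\det\colon Y_N\to Y_1$. The base has volume $m_1hR/w$. The form $x_2\cdots x_N$ has integral $\pm1$ on $\mathrm{SU}(N)$, so up to a power of $2$ the fibers have $(2\pi)^{g(N-1)}$ times the volume computed in \cite[Theorem~3.7]{Pra}. This is
\[
\frac{m_N}{m_1}\prod_{i=2}^N|\Disc F|^{i-1/2}\Bigl(\frac{(i-1)!^2}{(2\pi)^{2i-1}}\Bigr)^g\zeta_F(i)
=\frac{m_N}{m_1}\prod_{i=2}^N|\zeta_F^*(1-i)|,
\]
by the functional equation.
\end{proof}

\section{Kolyvagin classes}\label{S:Kol}

\subsection{Integration in a tower}
Put $F_Q=\prod_{\fl\in Q}F_\fl$ and $G_Q=G(F_Q)$. Let $B$ be the cellular chain complex of the extended building of $G_Q$. Let $\Lambda\to I$ be a resolution by injective smooth $\Lambda[G_Q]$-modules. For a closed subgroup $H$ and a bounded complex $M$ of smooth $\Lambda[H]$-modules, define
\[
\cH_j(H,M)=H_j\bigl((B\otimes M\otimes I)_H\bigr).
\]
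Thus $\cH$ is cohomology in the compact directions and homology in the others. We also allow an extra factor $\Z^g$ in the group, with building $\R^g$.

A compact subgroup has an open subgroup of pro-order prime to $p$. Its injective modules are therefore projective, and on them the norm identifies coinvariants with invariants. This gives the following properties.
\begin{itemize}
\item[(H1)] $\cH$ is a functor on the derived category, independent of the choices of resolution. So $\Ext^m_H(M,M')$ maps $\cH_j(H,M)$ to $\cH_{j-m}(H,M')$. It is covariant in $H$ and satisfies the projection formula. For compact $H$ it is $H^{-j}(H,M)$, and the covariance is corestriction. For $H=F_\fl^\times$ it is $H^{1-j}(H,M)$.
\item[(H2)] If $P=LU$ is parabolic, then $\cH(G_Q,\Ind_{P_Q}^{G_Q}M)=\cH(L_Q,M)$ for an $L_Q$-module $M$. This is Shapiro's lemma, since $U_Q$-coinvariants are exact and the modulus character is trivial in $\Lambda$.
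\item[(H3)] Let $C$ be the colimit, over all levels at $Q$, of the cochains of a closed union of strata of dimension $d$. For compact $H$, the complex $R\Gamma(H,M\otimes C)$ computes sheaf cohomology of $d$-dimensional spaces when $M$ is a module. Hence $\cH_j(H,M\otimes C)=0$ for $j<-d$ and all $H$. The group $\cH_{-d}(H,C)$ is the coinvariants of $H^d(C)$.
\end{itemize}
In particular, for the cochains $\overline C$ of the tower over $\Yb_N$, integration gives a map $\int\colon\cH_{-D_N}(G_Q,\overline C)\to\Lambda$. By Lemma~\ref{L:RBS}, a class in $H^m(G(F),\Lambda)$ defines an element of $\Ext^m_{G_Q}(\Lambda,\overline C)$.

\subsection{Local classes}
Let $\fl\in Q$. Then $H^*(F_\fl^\times,\Lambda)=\Lambda[u]\otimes\bigwedge(\val,\log)$, with $u$ of degree $2$. Write $\cS(\cdot)$ for locally constant $\Lambda$-valued functions of compact support, and $\ev$ for evaluation at $0$. In the sequence
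\begin{equation}\label{E:ev}
0\to\cS(F_\fl^\times)\to\cS(F_\fl)\xrightarrow{\ev}\Lambda\to0,
\end{equation}
the first term has $F_\fl^\times$-cohomology only in degree $1$, freely generated by the image of $1\in H^0(F_\fl^\times,\Lambda)$. So $\ev$ identifies $H^*(F_\fl^\times,\cS(F_\fl))$ with $H^{\ge1}(F_\fl^\times,\Lambda)$. Let $z_\fl\in\cH_0(F_\fl^\times,\cS(F_\fl))[t_\fl]$ be the class with $\ev z_\fl=\lambda_\fl$. Then $\lambda_\fl z_\fl=0$. At $t_\fl=0$, the class $z_\fl$ comes from $1_{\cO_\fl}\in H^0(\cO_\fl^\times,\cS(F_\fl))$.

Let $T$ be the diagonal torus. Define
\[
\xi_t\in\cH_0(G_Q,\cS(F_Q^N))[t]
\]
to be the image of $\bigotimes_\fl z_\fl^{\otimes N}\in\cH_0(T_Q,\cS(F_Q^N))[t]$. It has degree at most $N$ in each $t_\fl$.

The Chern classes over $F_\fl$ exist in the smooth cohomology of $G(F_\fl)$. Indeed, germs of continuous $F_\fl$-valued functions on a profinite set form henselian local rings. So the \'etale cohomology of the ring of continuous functions consists of the locally constant functions to $R\Gamma(F_\fl,\Lambda(i))$, and we apply this to the nerve of $G(F_\fl)$; cf.\ \cite{Sus}. Let $\lambda_{\fl,i}\in H^{2i-1}(G(F_\fl),\Lambda)[t_\fl]$ be the result of applying $\lambda_\fl$ to $c_i$. On the tower it equals the class $\omega_{\lambda_\fl}$ of weight $i$. By the Whitney formula, its restriction to $T$ is
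\begin{equation}\label{E:torus}
\sum_{a=1}^N\lambda^{(a)}\,\sigma_{i-1}(u_b:b\ne a),
\end{equation}
where $\lambda^{(a)}$ and $u_a$ come from the $a$th coordinate and $\sigma_{i-1}$ is the elementary symmetric function.

For $N\ge2$, let $P$ be the stabilizer of a hyperplane $W\subset F^N$, with Levi subgroup $L=\GL_{N-1}\times\GL_1$. Integration along $W$ gives a map $\cS(F_Q^N)\to\Ind_{P_Q}^{G_Q}\cS(F_Q)$. By (H2) and the K\"unneth formula, we get
\[
\rho(\xi_t)\in\bigoplus_{j\ge0}\cH_j(\GL_{N-1}(F_Q),\Lambda)\otimes\cH_{-j}(F_Q^\times,\cS(F_Q))[t].
\]

\begin{lemma}\label{L:local}\hfill
\begin{enumerate}
\item[(a)] We have $\lambda_{\fl,i}\,\xi_t=0$ for all $\fl$ and $i$.
\item[(b)] The class $\xi_0$ is $N!^\nu$ times the class of the $G(\cO_Q)$-invariant function $1_{\cO_Q^N}$.
\item[(c)] The component $j=0$ of $\rho(\xi_t)$ is $y_t\otimes\bigotimes_\fl z_\fl$, where $y_t$ has degree at most $N-1$ in each $t_\fl$, and $y_0$ is $N!^\nu$ times the class of $1\in H^0(\GL_{N-1}(\cO_Q),\Lambda)$.
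\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $Q=\{\fl\}$. Part (a) follows from \eqref{E:torus} and $\lambda_\fl z_\fl=0$. Part (b) holds because $[G(\cO/\fl):T(\cO/\fl)]\equiv N!\pmod{p^k}$.

For (c), write the standard representation of $L$ as $W\oplus\ell$. Then $c_N((W\oplus\ell)\otimes\ell^{-1})=0$. Applying $\lambda_\fl$ to this identity gives
\[
\sum_i(-u_N)^{N-i}\lambda_{\fl,i}=\pm\lambda^{(N)}\Pi(u_N)
\]
in $H^*(L(F_\fl),\Lambda)[t]$, where $\Pi$ is a monic polynomial whose coefficients are even classes on $\GL_{N-1}(F_\fl)$. By (a), the right side kills $\rho(\xi_t)$. Via $\ev$, the group $\cH_*(L(F_\fl),\cS(F_\fl))$ embeds in a module of polynomials in $u_N$, on which $\Pi(u_N)$ is injective. Hence $\lambda^{(N)}\rho(\xi_t)=0$.

Write the component $j=0$ as $y_t\otimes\val+y'_t\otimes\log$. The last equation says that $y'_t=ty_t$. Since $y_t'$ has degree at most $N$, the degree of $y_t$ is at most $N-1$. The value of $y_0$ follows from (b) and the Iwasawa decomposition.
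\end{proof}

For $\alpha\in H^{D_N}(G(F),\Lambda)$, define
\[
\kappa_N(t)(\alpha)=\int\alpha\cdot\ev(\xi_t)\in\Lambda[t].
\]
By Lemma~\ref{L:local}, this vanishes if $\alpha$ is divisible by some $\omega_{\lambda_\fl}$, and $\kappa_N(0)(\alpha)=N!^\nu\int_{\Yb_N}\alpha$.

\subsection{Selmer determinants}
For $i\ge2$, consider the mapping fiber of
\[
R\Gamma(\cO[1/p\fs],\Z_p(i))\to R\Gamma(\cO/\fc,\Z_p(i))\oplus\bigoplus_{v\mid p}H^2(F_v,\Z_p(i))[-2].
\]
Its $H^1$ is torsion-free by the choice of $\fc$. Its $H^3$ vanishes by Poitou--Tate duality and the choice of $\fs$. So it is represented by a map $\Z_p^{a+g}\to\Z_p^a$ in degrees $1$ and $2$.

Now reduce modulo $p^k$, invert the primes of $Q$, and remove the groups $H^2(F_\fl,\Lambda(i))$ in the same way as at $p$. By the localization sequence, the result is a complex
\[
M_i=\Lambda^{a+g}\oplus\Lambda^Q\to\Lambda^a,
\]
in which the new coordinates are the $\val_\fl$. Extend $\log_\fl$ and $\log_{\fq_j}$ to linear forms on $M_i$. The \emph{rows} of weight $i$ are the $a$ components of the differential and the $\nu$ forms $\lambda_\fl$. For $i=1$, let $M_1=(\cO[1/Q]^\times/\text{torsion})\otimes\Lambda$, with a basis extending a fixed basis of the units, and let the rows be the $\lambda_\fl$.

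Let $d_i(t)\in\bigwedge^{g_i}M_i[t]$ be the vector of maximal minors of the rows. Put $\mathbf f=\log_{\fq_1}\wedge\dots\wedge\log_{\fq_g}$. For $i\ge2$ and $t\in\F_p^Q$, the number $\langle\mathbf f,d_i(t)\rangle$ modulo $p$ is the determinant of a square matrix whose kernel is the Selmer group for $(A_i)$. Thus
\begin{equation}\label{E:primitive}
\Sel(Q,t)=0\text{ for }(A_i)\quad\Longrightarrow\quad\langle\mathbf f,d_i(t)\rangle\not\equiv0\pmod p.
\end{equation}

\subsection{Passage to the limit}
Choose $Q$ for each $k$ as in Lemma~\ref{L:primes}. Pass to a subsequence of $k$ along which $\nu$ is constant and each of the finitely many elements of $\Lambda$ under discussion converges in $\Z_p$. We keep the same notation for the limits.

In the limit, the rows at $t=0$ are independent, and their kernel in $M_i\otimes\Q_p$ is $K_{2i-1}(\cO)\otimes\Q_p$. Let $\beta_i(t)$ be the constant multiple of $d_i(t)$ with $\beta_i(0)=\beta_i$. For $i\ge2$, multiplicativity of Euler characteristics gives
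\begin{equation}\label{E:compare}
(\Nm\fc^i-1)(\Nm\fs^{i-1}-1)\,\beta_i(t)\doteq\delta_i(F)\,d_i(t)\prod_{v\mid p}\#H^2(F_v,\Z_p(i)).
\end{equation}

On the tower, a class $\omega_\phi$ of weight $i\ge2$ depends only on the restriction of $\phi$ to $H^1(\cO_{\Sigma\cup Q},\Lambda(i))$. This group differs from $\ker(M_i\to\Lambda^a)$ by groups of bounded order. In weight $1$, $\omega_\phi$ is pulled back along $\det$ and depends only on the restriction of $\phi$ to $\cO[1/Q]^\times$. So evaluation on products of $g_i$ classes of each weight $i$ defines, in the limit, an element $\kappa_N(t)$ of $\bigotimes_{i\le N}\bigwedge^{g_i}M_i\otimes\Q_p[t]$.

\begin{proposition}\label{P:rigid}
In the limit, each $\beta_i(t)$ has degree exactly $1$ in each $t_\fl$, and its coordinates are coprime in $\Q_p[t]$. Moreover,
\[
\kappa_N(t)\doteq N!^\nu m_N\,\beta_1(t)\otimes\dots\otimes\beta_N(t).
\]
\end{proposition}

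\begin{proof}
The degree is at most $1$, since $t_\fl$ occurs in only one row. Contraction with $\lambda_\fl$ kills $\beta_i(t)$. Writing $\partial_\fl$ for $\partial/\partial t_\fl$, we get
\[
\val_\fl(\beta_i(0))=0,\qquad\val_\fl(\partial_\fl\beta_i(0))=-\log_\fl(\beta_i)\ne0,
\]
by Lemma~\ref{L:primes}(b). So $\partial_\fl\beta_i(0)$ is not proportional to $\beta_i(0)$. If $\beta_i(t)=h(t)\beta'(t)$ with a scalar polynomial $h$ involving $t_\fl$, then $\beta'$ would not involve $t_\fl$, and these two vectors would be proportional. This proves the first sentence.

Contraction with any row kills $\kappa_N(t)$. Over $\Q_p(t)$ the rows of weight $i$ have a kernel of dimension $g_i\ge1$, so $\kappa_N(t)=h(t)\bigotimes_i\beta_i(t)$ for a rational function $h$. By coprimality, $h$ is a polynomial. Since $\kappa_N(t)$ has degree at most $N$ in each variable, $h$ is constant. Its value at $0$ is given by Proposition~\ref{P:volume}.
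\end{proof}

\section{Supersingular abelian varieties}\label{S:ss}

\subsection{The Eisenstein class}
All local degrees of $F$ at $q$ and $\infty$ are $2$. So $F$ splits the quaternion algebra ramified at $q$ and $\infty$, and it embeds in the endomorphism algebra of the $g$th power of a supersingular elliptic curve over $\overline\F_q$. Some isogenous variety $A$ has an action of $\cO$. Each $A[\fq_j^\infty]$ is supersingular of height $2$, so it is the Lubin--Tate group of $F_{\fq_j}$.

Let $\At$ be the inverse limit of $A$ under multiplication by positive integers. For an $F$-vector space $V$ of dimension $N$, put $\At_V=V\otimes_F\At$. It has an action of $\GL(V)$, and $R\Gamma(\At_V,\Lambda)=\Lambda$. Fix a generator of the prime-to-$q$ Tate module of $A$. Then $\At_V$ contains $V_f=V\otimes\A_f^q$. For a lattice $\mathcal L\subset V$, the map $\At_V\to\mathcal L\otimes_\cO A$ is, up to a universal homeomorphism, a Galois cover whose group is the closure of $\mathcal L$ in $V_f$.

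By purity, the cohomology of $\At_V$ with supports in compact subsets of $V_f$ is $\cS(V_f)[-2gN]$. There is no twist, because inseparable degrees are powers of $q^2\equiv1$. Forgetting supports gives a morphism
\[
\mu\colon\cS(V_f)\to\Lambda[2gN]
\]
in the derived category of $\GL(V)$-modules. The same construction on the strict henselization at $0$ gives the \emph{Euler class} $e\colon\Lambda\to\Lambda[2gN]$. Restriction to the henselization gives a homotopy $\mu\simeq e\circ\ev$.

The morphism $\mu$ is also equivariant for translation by $V\otimes F_\fc$. The derived coinvariants of $\cS(V_f)$ under this group are given by integration over it, because its lattices are uniquely $p$-divisible. Let $\cS^\circ(V_f)$ be the kernel of this integration. Then $\mu$ is canonically null on $\cS^\circ(V_f)$, so
\begin{equation}\label{E:null}
e\circ\ev\ \text{ has a canonical null-homotopy on }\cS^\circ(V_f).
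\end{equation}
On the kernel $\cS^{\circ\circ}(V_f)$ of $\ev$ in $\cS^\circ(V_f)$, this null-homotopy is a morphism
\[
\eta\colon\cS^{\circ\circ}(V_f)\to\Lambda[2gN-1],
\]
the \emph{Eisenstein class}. Its composite with the connecting map $\Lambda\to\cS^{\circ\circ}(V_f)[1]$ is $\pm e$.

\subsection{The Euler class}
Let $Z\cong\Z^g$ be generated by the central ideles that equal $q$ at one $\fq_j$ and $1$ elsewhere. Let $v_1,\dots,v_g$ be the dual basis of $H^1(Z,\Lambda)$. The homotopy quotient of $Y_N$ by $Z$ is classified by the subgroup $\Gamma\subset G(F)$ of elements lying in $q^\Z G(\cO_{\fq_j})$ for every $j$. Lemma~\ref{L:RBS} holds for $\Gamma$, with the same proof.

\begin{lemma}\label{L:Euler}
On $\Gamma$ we have $e\doteq\prod_{j=1}^g(b_j+v_jf_j)$, where $b_j$ is killed by $w_N=\#H^0(F,\Q/\Z(N))$, and $f_j$ restricts on $\ker(\Gamma\to Z)$ to a unit multiple of the class $\omega_{\log_{\fq_j}}$ of weight $N$.
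\end{lemma}

\begin{proof}
The formal group of $A^N$ is the product of its $\fq_j$-components, so $e$ is the product of their Euler classes. The $j$th component has a model over $\cO/\fq_j$ on which $G(\cO_{\fq_j})$ acts and on which multiplication by $q$ is the Frobenius endomorphism. On the \'etale topos, this endomorphism is inverse to the arithmetic Frobenius. So the Euler class for $G(\cO_{\fq_j})\times q^\Z$ over $\overline\F_q$ is the Euler class for $G(\cO_{\fq_j})$ over $\cO/\fq_j$.

By the self-intersection formula, the latter is the top Chern class of the tangent representation $(\cO/\fq_j)^N$. Let $b_j$ and $f_j$ be its components in $H^0$ and $H^1$ of the finite field. The assertion about $f_j$ is then the definition of $\omega$. The class $b_j$ is the geometric Chern class of the standard representation, since twisting by a character of $Z$ does not change geometric Chern classes. So it comes from the component of $c_N$ in $H^0(F,\Lambda(N))$, which $w_N$ kills.
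\end{proof}

\section{The integral in rank one}\label{S:one}

Fix $n\ge2$, and take $V=F$. Define a character $\Psi\colon\A_f^\times/F^\times\to\Z_p^\times$ by $\Psi(a)=(\Nm(a_p)|a|)^{n-1}$, where $\Nm(a_p)$ is the norm from $F\otimes\Q_p$. Modulo $p^k$ it is trivial at Kolyvagin primes. Let $\cS_v$ be $\cS(F_v)$ with the action $(a\varphi)(x)=\Psi(a)\varphi(x/a)$. If $\varphi\in\cS_v$ is fixed by $\cO_v^\times$, let $[\varphi]\in H^1(F_v^\times,\cS_v)$ be the class of the cocycle that vanishes on units and sends a uniformizer $\varpi$ to $\varphi$. Then $[\varpi\varphi]=[\varphi]$.

Let $S$ be a finite set of primes not dividing $\fc q$. Let $\TT_S$ be the homotopy quotient of $Y_1$ by $Z$ and by uniformizers at the primes of $S$. It is a union of tori of dimension $2g-1+\#S$. Its components are indexed by the ray class group of $\cO[1/Sq]$ modulo $\fc$, and its fundamental group is the group $U_S$ of units of that ring congruent to $1$ modulo $\fc$. For classes $z_v\in H^1(F_v^\times,\cS_v)$, consider
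\begin{equation}\label{E:integral}
\int_{\TT_S}\eta\Bigl((1_{1+\fc}-1_\fc)\otimes\bigotimes_{v\in S}z_v\otimes\bigotimes_{v\nmid S\fc q}1_{\cO_v}\Bigr)\in\Lambda .
\end{equation}
This is defined once one $z_v$ is given with values in $\ker\ev$, and it is then linear in each of the other classes. Adding a prime $v$ to $S$ with $z_v=[1_{\cO_v}]$ changes at most its sign.

Let $\Theta(t)\in\Lambda[t]$ be \eqref{E:integral} for $S=Q\cup\{v\mid p\}$, with the classes $z_\fl$ of Section~\ref{S:Kol} at $Q$ and the classes $[\Nm(x)^{n-1}1_{\cO_v}]$ at $v\mid p$. The last functions vanish near $0$ modulo $p^k$. For $v\mid p$, let $a_v\in\Z_p$ generate the ideal generated by the $\Psi(a)-1$ with $a\in F_v^\times$. By local duality, $a_v\doteq\#H^2(F_v,\Z_p(n))$.

\begin{proposition}\label{P:one}
There is a polynomial $\Tht(t)\in\Lambda[t]$ with the following properties.
\begin{enumerate}
\item[(a)] We have $\Tht(t)\prod_{v\mid p}a_v\doteq(\Nm\fs^{n-1}-1)\,\Theta(t)$.
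\item[(b)] Up to a unit, $\Tht(t)$ modulo $p$ depends only on $n$ modulo $r$.
\item[(c)] If $r\mid n-1$, then there is a structure of type $(B)$ such that $\Tht(t)\not\equiv0\pmod p$ whenever $\Sel(Q,t)=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $v\mid p$, let $h_v$ be the $\Z_p$-valued function $a_v^{-1}(\Psi-1)1_{\cO_v}$ on $F_v^\times$. For $a\in F_v^\times$, we have
\[
a_v\,(ah_v-h_v)=\Psi\cdot(1_{a\cO_v}-1_{\cO_v})-(\Psi(a)1_{a\cO_v}-1_{\cO_v}).
\]
So $ah_v-h_v$ extends continuously to $0$, with value $(1-\Psi(a))/a_v$. Let $z_v\in H^1(F_v^\times,\cS_v)$ be the class of the cocycle $a\mapsto ah_v-h_v$. The last term in the display is a coboundary, so $a_vz_v=-[\Psi1_{\cO_v^\times}]$. Define $\Tht(t)$ to be \eqref{E:integral} for $S=Q\cup\{\fs\}\cup\{v\mid p\}$, with the classes $z_\fl$, $[1_{\cO_\fs^\times}]$ and $z_v$.

(a) This follows by applying in turn the relations
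\[
[1_{\cO_\fs^\times}]=(1-\Nm\fs^{n-1})[1_{\cO_\fs}],\qquad
[\Psi1_{\cO_v^\times}]=(1-\Nm v^{n-1})[\Nm(x)^{n-1}1_{\cO_v}].
\]

(b) The character $\Psi$ modulo $p$ depends only on $n$ modulo $r$. If $a_v$ is a unit, then $z_v\doteq[\Psi1_{\cO_v^\times}]$. Otherwise $\Psi\equiv1$ on $F_v^\times$, and, as in \eqref{E:ev}, $z_v$ modulo $p$ is determined by the nonzero homomorphism $\lambda_v=\ev z_v\colon F_v^\times\to\F_p$. This is the reduction of a primitive multiple of the logarithm of the cyclotomic character. Up to a unit, it does not depend on $n$.

(c) Now $\Psi\equiv1\pmod p$. Work modulo $p$. The class $[1_{\cO_\fs^\times}]$ is, up to sign, the connecting class of \eqref{E:ev} at $\fs$. Hence
\[
\Tht(t)\equiv\pm\int_{\TT_S}e\prod_{v\in S-\{\fs\}}\lambda_v .
\]
The classes $b_j$ vanish on a torus, being reductions of torsion integral classes. So $e\doteq\prod_j\val_{\fq_j}\log_{\fq_j}$ by Lemma~\ref{L:Euler}. Up to a unit, the integral is therefore the ray class number times the determinant of the $2g-1+\#S$ functionals $\val_{\fq_j},\log_{\fq_j},\lambda_v$ on $U_S/p$.

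By Kummer theory and the choice of $\fc$, the classes in $H^1(\cO[1/Sq],\mu_p)$ that are trivial at $\fc$ form an extension of the $p$-torsion of the ray class group by $U_S/p$. The common kernel of our functionals on this group is $\Sel(Q,t)$, for the structure $(B)$ with $L_v=\ker\lambda_v$. If it vanishes, then both the class number and the determinant are prime to $p$.
\end{proof}

\section{Relating ranks $n$ and $n-1$}\label{S:Stokes}

Take $N=n$ and $V=F^n$. Let $f$ be the product of the $g$ classes $\omega_{\log_{\fq_j}}$ of weight $n$.

\begin{proposition}\label{P:Stokes}
Let $\alpha$ be a product of $g_i$ classes of each weight $i<n$. There is a polynomial $c(t,\alpha)\in\Lambda[t]$, of degree at most $n-1$ in each variable, such that
\[
w_n(\Nm\fc^n-1)\,\kappa_n(t)(\alpha f)\doteq w_n\,c(t,\alpha)\,\Theta(t),
\qquad c(0,\alpha)=n!^\nu\frac{m_n}{m_{n-1}}\int_{\Yb_{n-1}}\alpha .
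\]
The unit does not depend on $\alpha$.
\end{proposition}

\begin{proof}
We work with the group $\mathcal G=G_Q\times Z$ and the class $\xi=\xi_t\otimes[Z]\in\cH_g(\mathcal G,\cS(F_Q^n))[t]$, where $[Z]$ generates $H_g(Z,\Lambda)$.

\emph{Step 1: A relative class.}
Let $\Phi=\bigotimes_{v\nmid Qq}\Phi_v$, where $\Phi_v=1_{\cO_v^n}$ for $v\ne\fc$ and
\[
\Phi_\fc=1_{\cO_\fc^n}-\Nm\fc^n\,1_{\fc\cO_\fc^n}.
\]
Then $\Phi\otimes\cS(F_Q^n)\subseteq\cS^\circ(V_f)$ and $\Phi(0)=1-\Nm\fc^n$. The adelic translates of $\Phi$ define a $\mathcal G$-map from $\cS(F_Q^n)$ to the sections of the local system $\cS^\circ(V_f)$ on the tower over $Y_n^{\rm BS}$. So \eqref{E:null} gives a null-homotopy of $\Phi(0)\,e\circ\ev$ on that tower. The class $e$ itself is defined on the tower over $\Yb_n$.

Let $J$ be the mapping fiber of $\Lambda\to R\pi_*\Lambda$, a complex of sheaves supported on the boundary of $\Yb_n$. The class and the null-homotopy together form an element $\tilde e\in\Ext^{2gn}_{\mathcal G}(\cS(F_Q^n),R\Gamma(J))$ lifting $\Phi(0)\,e\circ\ev$. By Lemma~\ref{L:Euler},
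\[
w_n\int\tilde e\,\alpha\,\xi\doteq w_n(\Nm\fc^n-1)\,\kappa_n(t)(\alpha f).
\]

\emph{Step 2: Only two strata contribute.}
The restriction of $\alpha\xi$ to the boundary has homological degree $g-D_{n-1}$. A boundary stratum of type other than $(1,n-1)$ or $(n-1,1)$ has $\sum n_i^2\le(n-1)^2-1$ and $s\ge2$, so its dimension is less than $D_{n-1}-g$. By (H3), $\alpha\xi$ vanishes on the union of these strata. It therefore lifts to a class with compact support in the strata of types $(1,n-1)$ and $(n-1,1)$, which are open in the boundary and coincide if $n=2$.

Over these strata, $\pi$ is a bundle of tori of dimension $2g(n-1)$. Let $\pi_!$ denote integration along the fibers. It maps $J$ to $\Lambda[-2g(n-1)-1]$. By Stokes's theorem, $\int\tilde e\alpha\xi$ is the sum over these strata of the integrals of $\pi_!\tilde e$ against the lift of $\alpha\xi$.

\emph{Step 3: The constant terms.}
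Let $P=LU$ be the stabilizer of a subspace $W$ of dimension $b\in\{1,n-1\}$, and let $V''=V/W$. Take cohomology with supports in $V_f$, with supports in the preimage of $V''_f$, and without supports. Do this first on $\At_V$, then on the preimage of the strict henselization of $\At_{V''}$ at $0$, and then on the strict henselization of $\At_V$ at $0$. Omitting shifts, we get a coherently commutative diagram of complexes of $P(F)$-modules
\[
\begin{CD}
\cS(V_f)@>{m}>>\cS(V''_f)@>{\mu''}>>\Lambda\\
@V{\res}VV @V{\ev}VV @|\\
\cS(W_f)@>{\mu'}>>\Lambda@>{e''}>>\Lambda\\
@V{\ev}VV @| @|\\
\Lambda@>{e'}>>\Lambda@>{e''}>>\Lambda .
\end{CD}
\]
The outer square is the homotopy $\mu\simeq e\circ\ev$ for $V$, and the upper right square is the one for $V''$. The top row is equivariant for translations at $\fc$, so $m$ respects $\cS^\circ$ and the null-homotopies of $\mu$ and $\mu''$.

The group $U(F)$ is $\Lambda$-acyclic and acts trivially on the modules in the lower half of the diagram. So the lower half is inflated from $L(F)$. The section $\res\Phi$ also depends only on the Levi coordinate. Thus the lower half, evaluated on $\res\Phi$, is pulled back from the stratum.

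It follows that over the stratum, $\tilde e$ is represented by the class $e''\mu'(\res\Phi)$ together with a null-homotopy of its pullback to the face. This null-homotopy is the composite of $\mu'(\res\Phi)\simeq\ev(m\Phi)$ with \eqref{E:null} for $V''$. Since $\pi_!$ annihilates pullbacks, $\pi_!(m\Phi)$ is a class with coefficients in $\cS^{\circ\circ}(V''_f)$, and
\[
\pi_!\tilde e=\pm\eta(\pi_!(m\Phi)).
\]
The class $\pi_!(m\Phi)$ has degree $2g(b-n+1)$. If $b<n-1$, it is zero.

If $b=n-1$, it has degree $0$ and can be computed in each fiber. Consider first the characteristic function of the closure of a lattice $\mathcal L'\oplus\fa\subset W\oplus F$, and the torus with fundamental group $\operatorname{Hom}(\fa,\mathcal L')$. For $x\in\widehat\fa$, an element $u$ of this group acts on the fiber of $\At_V$ over $x$ as translation by $u(x)$. On that fiber, $m$ gives the pullback of the class of a point of $\mathcal L'\otimes A$. Its integral over the torus is therefore, up to a fixed orientation unit, the determinant of
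\[
\operatorname{Hom}(\fa,\mathcal L')\otimes\Z_p\to\mathcal L'\otimes\Z_p,\qquad u\mapsto u(x).
\]
This determinant is $(\Nm(x_p)/\Nm\fa)^{n-1}$. As $\fa$ varies, we get the translates of $\Nm(x_p)^{n-1}1_{\widehat\cO}$ under the $\Psi$-twisted action of Section~\ref{S:one}. At $\fc$ and $Q$, translation invariance shows that the test function is simply integrated along $W$. At $\fc$ this gives
\[
1_{\cO_\fc}-\Nm\fc\,1_\fc=\sum_{a\in(\cO/\fc)^\times}(1_{a+\fc}-1_\fc).
\]
So $\pi_!\tilde e$ is pulled back from the factor $Y_1$ of the stratum. There it is a multiple of the sum of $m_1$ translates of the class used to define $\Theta$.

\emph{Step 4: The remaining integral.}
The stratum of type $(n-1,1)$ is induced from $Y_{n-1}\times Y_1$. The level $\fc$ contributes $[G(\cO/\fc):P(\cO/\fc)]$ copies, and it multiplies $\pi_!$ by $\#U(\cO/\fc)$. The product of these two numbers is $m_n/(m_{n-1}m_1)$. By Step~3, $\pi_!\tilde e$ extends to $\Yb_{n-1}\times Y_1$, so the choice of lift in Step~2 is irrelevant. By (H2), we must integrate $\alpha\,\eta\cdot(\rho(\xi_t)\otimes[Z])$ over the tower of $\Yb_{n-1}\times Y_1$.

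Take the component $j$ of $\rho(\xi_t)$, and first multiply its $\GL_1$ factor by $[Z]$ and $\eta$. The result has homological degree $1-g-j$ on the tower of $Y_1$. By (H3) it vanishes for $j>0$. For $j=0$ it is a combination of point classes, of total mass $\pm m_1\Theta(t)$ by Lemma~\ref{L:local}(c). By the projection formula, we may then restrict $\alpha$ to the fibers $\Yb_{n-1}\times\{\text{point}\}$. The proposition follows with $c(t,\alpha)=(m_n/m_{n-1})\int\alpha\,y_t$.
\end{proof}

\begin{theorem}\label{T:formula}
In the limit, $\Tht(t)\doteq\delta_n(F)\,\langle\mathbf f,d_n(t)\rangle$, where both $\Tht(t)$ and $\langle\mathbf f,d_n(t)\rangle$ lie in $\Z_p[t]$.
\end{theorem}

\begin{proof}
Put $b(t)=n!^\nu m_n\bigotimes_{i<n}\beta_i(t)$. Let $\alpha$ run through the products attached to coordinates of the $M_i$. Propositions \ref{P:rigid} and~\ref{P:Stokes} give
\[
(\Nm\fc^n-1)\langle\mathbf f,\beta_n(t)\rangle\,b(t)\doteq\Theta(t)\,c(t),
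\]
where $c(t)$ is a vector of polynomials of degree at most $n-1$ in each variable. Also $c(0)\doteq b(0)\ne0$, by Proposition~\ref{P:volume}.

If $\Theta\ne0$, then $c(t)$ is a rational function times $b(t)$. The vector $b(t)$ has coprime coordinates and degree exactly $n-1$ in each variable, so this function is constant. By its value at $0$, it is a unit. Thus
\[
\Theta(t)\doteq(\Nm\fc^n-1)\langle\mathbf f,\beta_n(t)\rangle,
\]
and this holds also when $\Theta=0$. Now apply \eqref{E:compare} and Proposition~\ref{P:one}(a).
\end{proof}

\section{Smith theory in rank $p-1$}\label{S:Smith}

\begin{proposition}\label{P:Smith}
If $p$ is unramified in $F$, then $\delta_2(F)\cdots\delta_{p-1}(F)$ has $p$-adic valuation at most $0$.
\end{proposition}

\begin{proof}
Here $r=p-1$. Take $N=r$, and choose $Q$ for the structures $(C),(A_2),\dots,(A_r)$. Let $\alpha$ be the product of the classes $\omega_{\log_{\fq_j}}$ of all weights $i\le r$, omitting only the one with $i=1$ and $j=g$.

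We have $m_r\doteq\prod_{i=2}^r(\Nm\fc^i-1)$. For $2\le i\le r$, the number $\Nm\fs^{i-1}-1$ is a unit and $H^2(F_v,\Z_p(i))=0$ for $v\mid p$. Also $\beta_1(t)\doteq\kappa_1(t)$ is integral. So Proposition~\ref{P:rigid} and \eqref{E:compare} show that, in the limit,
\[
\kappa_r(t)(\alpha)\in\delta_2(F)\cdots\delta_r(F)\,\Z_p[t].
\]
It suffices to prove that $\kappa_r(t)(\alpha)\not\equiv0\pmod p$ for each large $k$. From now on we use $\F_p$-coefficients.

Let $\Yb(m)$ have level $T(\cO_\fl)\cdot\ker(G(\cO_\fl)\to G(\cO/\fl^m))$ at each $\fl\in Q$, for $m\ge1$. The group $\Z^{r\nu}$ of diagonal uniformizers acts on $C'=\varinjlim_mC^*(\Yb(m))$. By the definition of $\xi_t$, the polynomial $\kappa_r(t)(\alpha)$ is the integral of
\[
\alpha'=\alpha\prod_{\fl\in Q}\prod_{a=1}^r\lambda_\fl^{(a)}\in H^{D_r+r\nu}(\Z^{r\nu},C')[t].
\]

\emph{Step 1: The fixed locus.}
Let $E=F(\mu_p)$. Identify $\cO^r$ with $\cO[\zeta_p]=\cO_E$, and let $\gamma\in G(\cO)$ be multiplication by $\zeta_p$. Let $x$ be the deck transformation of $\Yb(m)$ given by $\gamma$ modulo $\fc$. The class $\alpha'$ is $\langle x\rangle$-equivariant, by Lemma~\ref{L:RBS}.

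By neatness, a fixed point of $x$ in a stratum with Levi subgroup $L$ comes from an element of order $p$ in $L(F)$. Such an element is irreducible on $F^r$, so $L=G$ and the element is conjugate to $\gamma$. The fixed points are thus the pairs $(h,y)\in X^\gamma\times G(\A_f)$, modulo $E^\times$ and the level, such that $y^{-1}\gamma y$ lies in $x$ times the level.

Outside $\fc$ and $Q$, this condition says that $y$ defines an $\cO_E$-stable lattice, and these lattices form one $E_v^\times$-orbit. At $\fc$ there is again one orbit, since the level has pro-order prime to $p$. At $\fl\in Q$, an element of order $p$ in the level is conjugate within it to a diagonal element, so there are $r!$ orbits, one for each ordering of the eigenvalues.

Hence the fixed locus is independent of $m$. Its homotopy quotient by $\Z^{r\nu}$ consists of $r!^\nu$ copies of a union of tori $\TT_E$. The components of $\TT_E$ are indexed by the ray class group of $\cO_E[1/Q]$ modulo $\fc$, and its fundamental group $U_E$ consists of the units of that ring congruent to $1$ modulo $\fc$.

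\emph{Step 2: Restriction to the fixed locus.}
Let $u$ generate $H^2(\langle x\rangle,\F_p)$. Kolyvagin primes split in $E$, and we index the primes above each one by $a\in\F_p^\times$. Since $k\ge2$, all our logarithms kill $\zeta_p$ modulo $p$. The classes $u_a$ vanish on $U_E$ and restrict to $au$ on $\langle x\rangle$. So by \eqref{E:torus}, the class $\omega_{\log_{\fq_j}}$ of weight $i$ restricts to a unit times
\[
u^{i-1}\sum_aa^{i-1}\log_{\fq_j,a}.
\]
Therefore $\alpha'$ restricts to $u^{gr(r-1)/2}\theta$, where $\theta$ has top degree on $\TT_E$. Up to a unit, $\theta$ is the product of the sums above and of the $\lambda_{\mathfrak L}$ for the primes $\mathfrak L$ of $E$ above $Q$.

The equivariant class of a fixed point has integral $1$. It restricts to the class of that point in the fixed locus times the Euler class of the normal representation, which is a nonzero multiple of $u^{gr(r-1)/2}$. By the localization theorem, an equivariant class vanishing on the fixed locus is killed by a power of $u$, and so has integral $0$. This applies to $R\Gamma(\Z^{r\nu},C')$ because the dimensions involved are bounded in $m$.

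Subtracting point classes from $\alpha'$ now gives
\[
\kappa_r(t)(\alpha)\doteq r!^\nu\int_{\TT_E}\theta\pmod p.
\]
There is no cancellation among the components. The normal representation is that of $\gamma$ on $X$ for all of them, and reordering the eigenvalues at $\fl$ changes $\prod_a\lambda_\fl^{(a)}$ and the orientation of $\Z^r$ by the same sign.

\emph{Step 3: Nonvanishing.}
Consider the classes in $H^1(E,\mu_p)$ that are trivial at $\fc$ and have valuation $0$ modulo $p$ outside $Q$. They form an extension of the $p$-torsion of the ray class group by $U_E/p$. As in Proposition~\ref{P:one}(c), it suffices to show that the factors of $\theta$ have no common kernel on this group, over the field $\F_p(t)$.

Under $H^1(E,\mu_p)=\bigoplus_{i=1}^rH^1(F,\F_p(i))$, that kernel is the sum of the Selmer groups for $(C),(A_2),\dots,(A_r)$. Here we use that, for $2\le i\le r$, every local class at $p$ has valuation $0$ and lifts to $\Z_p(i)$, and every local class at $\fs$ is unramified. Each summand vanishes for some value of $t$, and hence for generic $t$.
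\end{proof}

\section{Conclusion of the proof}\label{S:end}

\subsection{Totally complex fields}
Imaginary quadratic fields are abelian, so we may continue to assume that $g\ge2$.

Choose $Q$ for $(A_n)$. By \eqref{E:primitive}, some coefficient of $\langle\mathbf f,d_n(t)\rangle$ is a unit. Theorem~\ref{T:formula} then shows that $\delta_n(F)\in\Z_p$. It follows from the same theorem that $\delta_n(F)$ is a unit as soon as $\Tht\not\equiv0\pmod p$ for some choice of the sets $Q$ in Lemma~\ref{L:primes}.

Suppose that $\delta_n(F)$ is a unit, and choose $Q$ for $(A_n)$. Then $\Tht\not\equiv0\pmod p$. By Proposition~\ref{P:one}(b), the same is true for any $n'\ge2$ congruent to $n$ modulo $r$, so $\delta_{n'}(F)$ is a unit. This proves Theorem~\ref{T:div}.

If $r\mid n-1$, choose $Q$ for the structure in Proposition~\ref{P:one}(c). Then $\Tht\not\equiv0\pmod p$, which proves Theorem~\ref{T:main}(ii) for $F$. If $p$ is unramified, then Proposition~\ref{P:Smith} shows that the $p$-adic integers $\delta_2(F),\dots,\delta_{p-1}(F)$ are all units. Together with periodicity and (ii), this proves (i) for $F$.

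\subsection{Fields with real places}\label{S:real}
Write $\chi_F$ for the permutation character of $\Gal(\overline\Q/\Q)$ on the embeddings of $F$. We use the following theorem of Burns \cite{Bu}; see also \cite[(2.5)]{BdS}. If $\sum_jn_j\chi_{F_j}=0$ with $n_j\in\Z$, then $\prod_j\delta_n(F_j)^{n_j}$ is a power of $2$.

Suppose that $F$ has a real place. Put $F_0=\Q$ in case (i), and $F_0=F\cap\Q(\mu_p)$ in case (ii). Then $F_0$ is a real abelian field, so the conjecture holds for it. Let $L$ be the Galois closure of $F(\sqrt{-1})$ in $\mathbb C$, and let $c$ be complex conjugation. Choose $b\in\Q$ so that $\chi=\chi_F-b\chi_{F_0}$ vanishes at $c$.

Choose $a\in L\cap\R$, prime to $p$, that is negative at the given real place of $L\cap\R$ and positive at its other real places. Let $L'$ be the Galois closure of $L(\sqrt a)$. In case (i), $L'$ is unramified at $p$. If $\sigma\in\Gal(L'/\Q)$ commutes with $c$, then $\sigma$ preserves $L\cap\R$ and $\sigma\sqrt a$ is imaginary. So $\sigma a<0$, and $\sigma$ is trivial on $L\cap\R$. In particular, if $c\in\langle\sigma\rangle$, then $\sigma|_L=c$ and $\chi(\sigma)=0$.

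Artin's induction formula for $\mathcal G=\Gal(L'/\Q)$ reads
\[
\chi=\sum_{C\subseteq C'}\frac{\mu([C':C])\,\chi(\sigma_{C'})}{[\mathcal G:C]}\,\chi_{(L')^C},
\]
where $C\subseteq C'$ are cyclic subgroups, $\sigma_{C'}$ generates $C'$, and $\mu$ is the M\"obius function. If $\chi(\sigma_{C'})\ne0$, then $C'$ contains no complex conjugation, and it fixes $F_0$ because $F_0$ is Galois over $\Q$. So every field $(L')^C$ that occurs is totally complex and satisfies the same hypothesis, (i) or (ii), as $F$. Burns's theorem now shows that $\delta_n(F)$ is a $p$-adic unit. This completes the proof of Theorem~\ref{T:main}.

\section{Examples}\label{S:ex}

\subsection{Fields ramified only at $2$ and $3$}
If $|\Disc F|$ is a power of $2$, as for $F=\Q(2^{1/2^m})$, then Theorem~\ref{T:main}(i) gives Lichtenbaum's conjecture for all $n\ge2$. If $F$ is ramified only at $2$ and $3$, then (ii) applies at $p=3$ whenever $n$ is odd or $\sqrt{-3}\in F$. So the conjecture holds in those cases too.

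\subsection{A nonsolvable quintic field}
Let $F=\Q[x]/(x^5-x-1)$. Its Galois closure has group $S_5$, and $\Disc F=19\cdot151$. For every $n\ge2$, the number $\delta_n(F)$ is a product of powers of $2$, $19$ and $151$. The prime $19$ is absent if $n\equiv1\pmod{18}$, and $151$ is absent if $n\equiv1\pmod{150}$. Thus Lichtenbaum's conjecture holds for $F$ whenever $n\equiv1\pmod{450}$.

\end{document}
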